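\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Pic}{\operatorname{Pic}}

\title{The $\mu$-constant problem for normal surface singularities of arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  \noindent
  We show that a one-parameter deformation of a normal surface singularity is
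  topologically trivial if and only if its nearby fiber has the integral
  homology of a point. If the nearby fiber merely has Euler characteristic $1$,
  there is one kind of exception, in which a rational non-Gorenstein
  singularity deforms to a surface with at most rational double points.
  In particular, $\mu$-constant families of Gorenstein, of non-rational and of
  determinantal surface singularities do not split and are topologically trivial.
\end{abstract}

\vspace{0.5cm}
This paper determines when a family of normal surface singularities with
constant Milnor number is topologically trivial. We assume nothing about the
embedding dimension or the canonical class, and the singular point is a priori
allowed to split. The answer is theorem \ref{thm:Main}. For surfaces in $\CC^3$
the problem was recently solved by OpenAI \cite{OAI26}, and we use their
comparison of Euler characteristics on a log minimal model. Three further
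arguments are needed in general. The first excludes exceptional curves which
disappear in the nearby fiber, as they do in the Tjurina transform of a
determinantal singularity. The second produces a simultaneous resolution
without the numerical criteria available for Gorenstein singularities. The
third treats nearby fibers with only quotient singularities, where the
comparison of Euler characteristics does not suffice and where all the
exceptions occur.

Section 1 collects the definitions and the results we quote, states the main
theorem and explains the plan of the proof on two examples. Section 2 contains
the topological and local preparations. In section 3 we apply them to
deformations whose nearby fiber has Euler characteristic $1$.

\section{Background and techniques}

\begin{definition}
  A \textit{deformation} of a normal surface singularity
  $(X_0,0)\subset(\CC^N,0)$ is a flat holomorphic germ
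  $f:(\cX,0)\to(\CC,0)$ with special fiber $X_0$. We choose a representative
  $\cX\subset B\times\Delta$, where $B$ is a Milnor ball for $X_0$ and $\Delta$
  is a sufficiently small disc. For $t\neq0$ we call $X_t=f^{-1}(t)$ the
  \textit{nearby fiber}.
\end{definition}

\noindent
The space $\cX$ is contractible, normal and Cohen-Macaulay, and $f$ is a
topological fiber bundle over the punctured disc $\Delta^*$. The nearby fiber is
a normal Stein surface, possibly singular, whose boundary is identified with the
link $L$ of $X_0$. We write $\Sigma$ for the union of $\{0\}$ and the singular
points of all fibers. We shrink $B$ and then $\Delta$ whenever necessary, and we
use the open ball for coherent cohomology. Singular cohomology has integer
coefficients unless others are shown.

One always has $b_1(X_t)=0$, see lemma \ref{lem:H1}, so that
$\chi(X_t)=1+b_2(X_t)$. Suppose that $f$ is part of a two-parameter deformation
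with smooth general fiber. Then $(X_0,0)$ and all germs $(X_t,x)$ are smoothed,
and their \textit{Milnor numbers} $\mu$ are the second Betti numbers of these
smoothings. Additivity of the Euler characteristic gives
\begin{equation}
  \mu(X_0,0)=\sum_{x\in X_t}\mu(X_t,x)+b_2(X_t).
  \label{eqn:Mu}
\end{equation}
Thus the total Milnor number is constant precisely when $\chi(X_t)=1$. This is
in particular the case if one point of $X_t$ has Milnor number $\mu(X_0,0)$.
Since the condition makes sense without any smoothing, we take it as the
definition.

\begin{definition}
  A deformation is \textit{$\mu$-constant} if $\chi(X_t)=1$.

  It is \textit{equisingular} if there is a projective modification
  $\cZ\to\cX$, which is an isomorphism over $\cX\setminus\Sigma$ and restricts
  to a resolution of every fiber, such that $\cZ\to\Delta$ is a submersion and
  the exceptional set is a simple normal crossing divisor $\cE$ all of whose
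  strata are smooth over $\Delta$.
\end{definition}

\noindent
In an equisingular deformation the pair $(\cZ,\cE)$ is differentiably trivial
over $\Delta$ by Ehresmann's theorem. The fibers of $\cE$ are connected, so
$X_t$ has at most one singular point, and its resolution graph is that of $X_0$.
Collapsing the fibers of $\cE$ gives a homeomorphism $\cX\cong X_0\times\Delta$
over $\Delta$, i.e.\ the deformation is \textit{topologically trivial}.

\subsection{Models of a deformation}

A \textit{model} is a projective modification $\pi:\cY\to\cX$ with $\cY$ normal
which is an isomorphism over $\cX\setminus\Sigma$. Its fibers over $\Delta$ are
denoted by $Y_t$. An exceptional prime divisor is \textit{vertical} if it is
mapped to $0$, and \textit{horizontal} otherwise. Vertical divisors are
projective surfaces. On any model we write
\[
  H=\text{sum of the horizontal divisors},\qquad
  V=\text{sum of the vertical divisors},
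\]
and $S_0$ for the strict transform of $X_0$. Nef means nef over $\cX$, and
$\QQ$-factoriality refers to divisors defined near all of $\pi^{-1}(0)$.

For klt, plt, dlt and lc pairs we follow \cite{KM98}. We use the minimal model
theory of threefolds for projective morphisms over an analytic germ, or
equivalently over the excellent ring $\cO_{\cX,0}$. For this setting see
\cite{Fuj22a}, \cite{Fuj22b} and \cite[Theorem G]{BMP23}. The following known
results will be needed.

\begin{enumerate}[(T1)]
  \item \textit{Semistable reduction} (\cite{KKMS}, \cite[7.17]{KM98}).
    After a base change $t=u^e$ there is a smooth model $\cW$ on which $W_0$ is
    reduced and $H+W_0$ has simple normal crossings.

  \item \textit{The minimal model program.} If $(\cY,\Theta)$ is a
    $\QQ$-factorial dlt pair on a model, the $(K_\cY+\Theta)$-program over $\cX$
    can be run. It ends with a $\QQ$-factorial dlt pair whose log canonical
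    divisor is nef. A Cartier divisor of degree zero on a contracted ray
    descends along the contraction. If $(\cY,\Theta')$ is lc, every
    $(K_\cY+\Theta')$-negative extremal ray contains a curve $C$ with
    $(K_\cY+\Theta')\cdot C\geq-6$.

  \item \textit{The negativity lemma} (\cite[3.39]{KM98}). If $Z$ is an
    exceptional $\RR$-Cartier divisor of a projective modification between
    normal spaces and $-Z$ is relatively nef, then $Z$ is effective. In
    particular the cohomology classes of the exceptional divisors of a smooth
    model are linearly independent.

  \item \textit{The logarithmic Bogomolov-Miyaoka-Yau inequality.} Let $(S,B_S)$
    be a projective dlt surface pair with $B_S$ reduced and $K_S+B_S$ nef. Then
    \[
      0\leq(K_S+B_S)^2\leq3\,\chi(S\setminus B_S).
    \]
    This follows from \cite[Theorem 0.1]{Lan03} and abundance for surfaces,
    because the orbifold Euler number is obtained from $\chi(S\setminus B_S)$ by
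    subtracting $1-1/|G|$ for each singularity $\CC^2/G$ of $S\setminus B_S$.

  \item \textit{Specialization of Euler characteristics} (\cite{Ver81}). For
    $y\in Y_0$ let $M_y$ be the local nearby fiber of $f\circ\pi$ at $y$, and put
    $\nu(y)=\chi(M_y\setminus H)$. The function $\nu$ is constructible and
    \[
      \chi(Y_t\setminus H)=\int_{\pi^{-1}(0)}\nu\,d\chi .
    \]
\end{enumerate}

\subsection{Earlier results and the main theorem}

L\^e and Ramanujam \cite{LR76} proved that a $\mu$-constant family of isolated
hypersurface singularities of dimension $\neq2$ has constant topological type.
Parameswaran \cite{Par91} extended this to complete intersections, and Buchweitz
and Greuel \cite{BG80} treated arbitrary reduced curves. Nu\~no-Ballesteros,
Or\'efice-Okamoto and Tomazella \cite{NOT} obtained a version for determinantal
singularities. It again excludes dimension $2$, and it assumes that the singular
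point does not split. That it cannot split is a theorem of Gabrielov, Lazzeri and
L\^e for hypersurfaces, extended to complete intersections in \cite{CNOT}.

For surfaces, Laufer \cite{Lau83} and Koll\'ar and Shepherd-Barron
\cite[\S2]{KSB88} gave criteria for simultaneous resolution in terms of the
resolution graphs of the fibers. Okuma \cite{Oku04} gave a criterion for
Gorenstein singularities in terms of Wahl's invariant $-P\cdot P$. In \cite{OAI26}
it is shown that $\mu$-constant families of surfaces in $\CC^3$ are topologically
trivial, and even that their defining functions are. The main case of that proof
consists in verifying Okuma's criterion. We treat all normal surface
singularities.

\begin{theorem}[Main theorem]
  Let $f:\cX\to\Delta$ be a $\mu$-constant deformation of a normal surface
  singularity $(X_0,0)$. Then exactly one of the following holds.
  \begin{enumerate}[(a)]
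    \item The deformation is equisingular.
    \item The singularity $(X_0,0)$ is rational and not Gorenstein, $X_t$ has at
      most rational double points, and the canonical class of $X_t$ is a nonzero
      torsion element of $H^2(X_t)$.
  \end{enumerate}
  \label{thm:Main}
\end{theorem}

\noindent
No base change is needed in (a). In case (b) we have $H_1(X_t)\neq0$, while a
topologically trivial deformation has no vanishing cohomology. This gives the
first corollary.

\begin{corollary}
  For a deformation of a normal surface singularity the following are
  equivalent: $X_t$ has the integral homology of a point; the deformation is
  topologically trivial; the deformation is equisingular.
\end{corollary}

Recall that $X_0$ is \textit{determinantal} if it is defined by the $s$-minors of
a holomorphic $m\times n$ matrix and has codimension $(m-s+1)(n-s+1)$. A
determinantal deformation is one obtained by perturbing the matrix. By the
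theorems of Hilbert-Burch and Schaps \cite{Sch77}, every deformation of a normal
surface singularity in $\CC^4$ is of this kind.

\begin{corollary}
  A $\mu$-constant deformation of a normal surface singularity
  $(X_0,0)\subset(\CC^N,0)$ is equisingular in each of the following cases:
  $X_0$ is Gorenstein; $X_0$ is not rational; the deformation is determinantal.
  For $N\geq4$ the embedded topological type is then constant as well.
  \label{cor:Classes}
\end{corollary}

\noindent
This settles the two-dimensional case left out in \cite{NOT}, without the
assumption that the singular point does not split.

\subsection{Two examples and the plan of the proof}

Case (b) does occur. For $n\geq2$ and $d\geq1$ let $\ZZ/n$ act on $\CC^3$ with
weights $(1,-1,1)$ and consider the family (cf.\ \cite{Wah81}, \cite{KSB88})
\[
  X_t=\{vw=(z^n-t)^d\}\big/(\ZZ/n).
\]
For $t\neq0$ the action is free. The fibers of the function $z$ on the
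hypersurface are annuli, except for $n$ nodal curves, so $\chi(X_t)=1$. The
cyclic quotient singularity $X_0$ of order $dn^2$ has turned into one point of
type $A_{d-1}$. Both have Milnor number $d-1$, but their links differ.

The second example shows a difficulty which does not arise for hypersurfaces.
Let $\cX$ be defined by the $2$-minors of
\[
  A=\begin{pmatrix} x_0 & x_1 & x_2\\ x_1+t & x_2 & x_3\end{pmatrix}.
\]
Its Tjurina transform $\{\lambda A=0\}\subset\cX\times\PP^1$ is a smooth model
whose exceptional set is the single curve $\{0\}\times\PP^1$. No exceptional
divisor records that the singularity disappears. The curve is recorded instead
by a class in $H_2(X_t)$, as shown for such determinantal singularities by
Fr\"uhbis-Kr\"uger and Zach \cite{FKZ15}, \cite{Zach16}.

\vspace{0.3cm}
\noindent
\textit{Step I: Exceptional curves.}
If $b_2(X_t)=0$, then every exceptional curve of a $\QQ$-factorial model lies on
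an exceptional divisor (corollary \ref{cor:NoSmall}).

\vspace{0.3cm}
\noindent
\textit{Step II: The nearby fiber has a non-quotient singularity.}
By step I, the argument of \cite{OAI26} applies to a semistable log minimal
model. It shows that $(K+H)^2$ vanishes on all vertical divisors. We remove these
divisors by a second minimal model program. Another count of Euler
characteristics then shows that the resulting model is locally a product.

\vspace{0.3cm}
\noindent
\textit{Step III: The nearby fiber has only quotient singularities.}
We pass to the canonical cover. Outside case (b), its generating $2$-form is exact
on the nearby fiber. By Stokes' theorem it is then square integrable on the
special fiber. So $X_0$ is a quotient singularity, and the problem reduces to
rational double points.

\section{Topology of the nearby fiber}

The special fiber of a canonical cover need not be normal. In this section we
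therefore work slightly more generally. A \textit{family} is a function $f$ on a
normal threefold germ $(\cX,0)$ such that $\cX$ is smooth and $f$ is a submersion
at all points of $X_0\setminus\{0\}$. The notation of section 1 carries over. The
nearby fiber is still normal. The link $L$ of $X_0$ is connected by Grothendieck's
connectedness theorem, and hence so is $X_t$. We put
\[
  U=\cX\setminus\{0\},\qquad \cX^*=\cX\setminus X_0 .
\]

\subsection{The first cohomology group}

For smoothings, the last part of the next lemma is due to Greuel and Steenbrink
\cite{GS83} and to Looijenga and Wahl \cite{LW86}. Their arguments also work for
singular $X_t$.

\begin{lemma}
  Let $f$ be a family and $\cW$ a smooth model.
  \begin{enumerate}[(i)]
    \item The maps $H^1(X_t)\to H^1(W_t)\to H^1(L)$ are injective. In particular
      the monodromy acts trivially on these groups.
    \item The restriction $H^1(U)\to H^1(X_t)$ is bijective.
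    \item If $X_0$ is normal, then $H^1(X_t)=0$ and the first Chern class gives an
      injection $\Pic(U)\to H^2(X_t)$.
  \end{enumerate}
  \label{lem:H1}
\end{lemma}

\begin{proof}
  (i) The first map is injective because $W_t\to X_t$ has connected fibers. Since
  $X_t$ is a Stein surface and these fibers are points or curves, $H_3(W_t)=0$. By
  duality $H^1(W_t,L)=0$, so the second map is injective. The boundaries form a
  trivial bundle over $\Delta$, whence the claim on the monodromy.

  (ii) By (i), the Wang sequence reads
  $0\to\ZZ\to H^1(\cX^*)\to H^1(X_t)\to0$, where $\ZZ$ is generated by
  $dt/2\pi i t$. The Gysin sequence of the smooth connected divisor
  $X_0\setminus\{0\}$ in $U$ is
  \[
    0\to H^1(U)\to H^1(\cX^*)\to\ZZ\to H^2(U)\to H^2(\cX^*).
  \]
  The class $dt/2\pi it$ has residue $1$. This proves (ii), and also shows that
  $H^2(U)\to H^2(\cX^*)$ is injective.

  (iii) Now $\cX$ has depth $3$ at the origin, so $H^1(U,\cO)=0$. A unit on $U$
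  extends to a unit on the contractible space $\cX$ and therefore has a logarithm.
  The exponential sequence gives $H^1(U)=0$ and $\Pic(U)\subset H^2(U)$. Hence
  $H^1(X_t)=0$, and by the Wang sequence $H^2(\cX^*)$ injects into $H^2(X_t)$.
\end{proof}

\subsection{Exceptional curves}

\begin{lemma}
  Let $f$ be a family and $\cW$ a smooth model. The kernel of
  $H^2(\cW;\QQ)\to H^2(W_t;\QQ)$ is spanned by the classes of the vertical
  divisors.
  \label{lem:Kernel}
\end{lemma}

\begin{proof}
  Let $c$ be in the kernel. By the Wang sequence and lemma \ref{lem:H1}(i), its
  restriction to $\cW\setminus W_0$ is the image $\delta(\beta)$ of a class
  $\beta\in H^1(W_t;\QQ)$ under the connecting map. On the boundary
  $L\times\Delta$ the class $c$ vanishes, because it vanishes on $L\times\{t\}$.
  Hence $\delta(\beta|_L)=0$ on $L\times\Delta^*$. For a trivial bundle $\delta$
  is injective, so $\beta|_L=0$, and $\beta=0$ by lemma \ref{lem:H1}(i).

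  Thus $c$ vanishes on $\cW\setminus W_0$ and is a combination of the components
  of $W_0$. Since the divisor $W_0$ is principal, $S_0$ can be eliminated from this
  combination.
\end{proof}

\begin{corollary}
  Let $f$ be a $\mu$-constant deformation and $\cY$ a $\QQ$-factorial model. Then
  the exceptional set of $\cY\to\cX$ is $H\cup V$.
  \label{cor:NoSmall}
\end{corollary}

\begin{proof}
  Choose a smooth model $g:\cW\to\cY$ and a relatively ample divisor $P$ on $\cY$.
  Because $H^2(X_t;\QQ)=0$, a class in $H^2(W_t;\QQ)$ is determined by its degrees
  on the exceptional curves. By negative definiteness these curves form a basis.
  The class $g^*P|_{W_t}$ is invariant under the monodromy, so it is the
  restriction of a combination of horizontal divisors. By lemma \ref{lem:Kernel},
  $g^*P$ is cohomologous to $-Z$ for an exceptional $\QQ$-divisor $Z$ of
  $\cW\to\cX$.

  By (T3), $Z$ is effective. It has degree zero on the fibers of $g$, so (T3) also
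  gives $Z=g^*g_*Z$. Every curve $C\subset\cY$ contracted over $\cX$ therefore
  satisfies $g_*Z\cdot C=-P\cdot C<0$, and lies in the support of $g_*Z$.
\end{proof}

\subsection{Points on two boundary divisors}

The following local description will let us compute the function $\nu$ of (T5).

\begin{lemma}
  Let $D_1,D_2$ be reduced $\QQ$-Cartier divisors through a point $y$ of a
  threefold $\cY$, such that $(\cY,D_1)$ is plt and $(\cY,D_1+D_2)$ is lc. There is
  a finite abelian cover of germs $\tilde\cY\to(\cY,y)$, \'etale in codimension one
  and outside $D_1\cup D_2$, on which the preimage $\tilde D_i$ of $D_i$ is the
  divisor of a semi-invariant function $z_i$. The surface $\tilde D_1$ is normal,
  and one of the following holds.
  \begin{enumerate}[(i)]
    \item $\tilde\cY$ is smooth and $z_1,z_2$ are part of a coordinate system.
    \item $\tilde\cY\cong\{vw=\varphi(z_1,z_2)\}\subset\CC^4$ with $\varphi(0)=0$,
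      and $\{y\}$ is an lc center of $(\cY,D_1+D_2)$.
  \end{enumerate}
  \label{lem:Local}
\end{lemma}

\begin{proof}
  Choose equations $h_i$ for Cartier multiples $m_iD_i$, adjoin roots
  $z_i=h_i^{1/m_i}$, normalize, and take the germ at a point over $y$. This cover
  has the stated ramification. By \cite[5.20]{KM98}, $(\tilde\cY,\tilde D_1)$ is plt
  and $(\tilde\cY,\tilde D_1+\tilde D_2)$ is lc. So $\tilde\cY$ is Cohen-Macaulay
  and $\tilde D_1$ is normal \cite[5.22, 5.51]{KM98}.

  Let $C=\{z_1=z_2=0\}$. By adjunction $(\tilde D_1,C)$ is lc, so $C$ is a reduced
  curve which is smooth or has a node \cite[2.31]{Kol13}. The map $(z_1,z_2)$ is a
  flat deformation of $C$. If $C$ is smooth, we are in case (i). Otherwise the
  versal deformation of the node gives the equation in (ii). In that case
  $(\tilde D_1,C)$ is not plt, so by adjunction the closed point is an lc center on
  $\tilde\cY$, and therefore on $\cY$.
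\end{proof}

\subsection{Exact two-forms}

If $X_t$ has only quotient singularities, we regard it as an orbifold. A
holomorphic $2$-form on its smooth part extends over the orbifold charts and has a
de Rham class in $H^2(X_t;\CC)$.

\begin{lemma}
  Let $f$ be a family whose nearby fiber has only quotient singularities. Let
  $\Omega$ be a holomorphic $3$-form on $\cX\setminus\Sigma$, and let
  $\Omega_t=\Omega/df$ be the induced $2$-form on $X_t$. If $\Omega_t$ is exact for
  all $t\neq0$, then
  \[
    \int_{X_0\setminus\{0\}}\Omega_0\wedge\overline{\Omega_0}<\infty .
  \]
  \label{lem:L2}
\end{lemma}

\begin{proof}
  Write $\Omega_t=d\eta_t$ for $t\neq0$. By Stokes' theorem
  \[
    \int_{X_t}\Omega_t\wedge\overline{\Omega_t}
    =\int_L\eta_t\wedge\overline{\Omega_t}.
  \]
  As $\overline{\Omega_t}$ is exact on the closed manifold $L$, the right hand side
  does not change if we replace $\eta_t|_L$ by another primitive of $\Omega_t|_L$.
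  Fix a metric on $L$ with Green operator $\mathsf G$, and take the primitive
  $d^*\mathsf G(\Omega_t|_L)$. The forms $\Omega_t|_L$ depend smoothly on
  $t\in\Delta$, so the integrals stay bounded as $t\to0$.

  The form $\Omega_t\wedge\overline{\Omega_t}$ is nonnegative, and $f$ is a
  submersion along $X_0\setminus\{0\}$. Hence the same bound holds for the integral
  over every compact subset of $X_0\setminus\{0\}$.
\end{proof}

\section{Application to $\mu$-constant deformations}

From now on $f$ is a $\mu$-constant deformation of a normal surface singularity.
By lemma \ref{lem:H1} the groups $H^2(X_t)$ and $\Pic(U)$ are finite.

\subsection{Removing the vertical divisors}

In this subsection and the next we assume that $X_t$ has a singular point which is
not a quotient singularity. We make the base change of (T1), which affects neither
$X_0$ nor the nearby fiber, and keep the notation $\cX$ and $t$. It will be undone
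in proposition \ref{prop:NonQuotient}.

Run the $(K_\cW+H+W_0)$-program on the model of (T1). We obtain a $\QQ$-factorial
model $\pi:\cY\to\cX$ for which $Y_0=S_0+V$ is reduced and $(\cY,H+Y_0)$ is dlt.
Since $Y_0$ is principal, the divisor
\[
  D:=K_\cY+H
\]
is nef. Once corollary \ref{cor:NoSmall} is available, the next lemma follows by
the argument given for hypersurfaces in \cite{OAI26}.

\begin{lemma}
  We have $H\neq0$ and $\chi(Y_t\setminus H)=0$. Moreover $D^2\cdot S=0$ for every
  vertical divisor $S$.
  \label{lem:BMY}
\end{lemma}

\begin{proof}
  The surface $Y_t$ is klt, so it has only quotient singularities, and
  $Y_t\to X_t$ is not an isomorphism. Thus $H\neq0$, and $Y_t\setminus H$ is the
  complement of $r\geq1$ points in $X_t$. The fiber $\pi^{-1}(0)$ is connected and
  of positive dimension. By corollary \ref{cor:NoSmall} it lies in $H\cup V$.

  Suppose $y\in\pi^{-1}(0)$ lies on at least two components of $H+Y_0$. We claim
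  that $\nu(y)=0$. The zero-dimensional lc centers of a dlt threefold pair are the
  points on three boundary components, and there the pair has simple normal
  crossings. If $y$ lies on exactly two components, we are therefore in case (i) of
  lemma \ref{lem:Local}. In both situations a finite unramified cover of
  $M_y\setminus H$ is homotopy equivalent to a torus of positive dimension. This
  proves the claim.

  Every other point of $\pi^{-1}(0)$ lies in $S\setminus B_S$ for a unique vertical
  divisor $S$, where $B_S$ is the curve cut out on $S$ by the other components of
  $H+Y_0$. At such a point $\cY$ is a deformation of the normal germ $(S,y)$. So
  $\nu(y)\geq1$ by lemma \ref{lem:H1}(iii), with equality outside the finitely many
  singular points of $S$.

  The threefold $\cY$ is smooth at the general point of every curve on $S$. Hence
  adjunction gives $D|_S=K_S+B_S$, with $(S,B_S)$ dlt and $B_S$ reduced. Now (T5)
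  and (T4) yield
  \[
    0\;\geq\;1-r\;=\;\chi(Y_t\setminus H)\;\geq\;\sum_S\chi(S\setminus B_S)
    \;\geq\;\frac13\sum_S D^2\cdot S .
  \]
  All terms of the last sum are nonnegative, so equality holds throughout.
\end{proof}

\begin{proposition}
  There is a $\QQ$-factorial model $\cY'$, isomorphic to $\cY$ over $\Delta^*$,
  which has no vertical divisors and for which $(\cY',H)$ is dlt and
  $(\cY',H+Y'_0)$ is lc.
  \label{prop:NoVertical}
\end{proposition}

\begin{proof}
  Choose $k>0$ such that $kD$ is Cartier, and a rational number
  $0<\varepsilon<1/(6k+1)$. We run the program for the dlt pair
  $(\cY,H+\varepsilon V)$, whose log canonical divisor is $D+\varepsilon V$.

  Consider an extremal ray on which $D+\varepsilon V$ is negative. As $D$ is nef,
  $V$ and $D+V$ are negative on it too. The pair $(\cY,H+V)$ is lc, so the ray
  contains a curve $C$ with $(D+V)\cdot C\geq-6$. If $D\cdot C$ were positive, we
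  would get
  \[
    (D+\varepsilon V)\cdot C=(1-\varepsilon)\,D\cdot C+\varepsilon\,(D+V)\cdot C
    \geq\frac{1-\varepsilon}{k}-6\varepsilon>0 .
  \]
  So $D\cdot C=0$ and $kD$ descends along the contraction. After the step, $kD$ is
  again Cartier and nef, and the two divisors $D$ have the same pullback to a common
  resolution. In particular the pair with boundary $H+Y_0$ stays lc, and
  $D^2\cdot S=0$ still holds for every surviving vertical divisor $S$. Only curves
  in $V$ are affected. The same reasoning applies to all later steps.

  Let $\cY'$ be the final model. On it both $D$ and $D+\varepsilon V$ are nef.
  Suppose $V\neq0$. Since $Y'_0$ is connected and $V$ is $\QQ$-Cartier,
  $\Gamma=V\cdot S_0$ is a nonzero effective compact $1$-cycle. Using
  $D^2\cdot V=0$ and $V\sim-S_0$ we find
  \[
    0\leq D\cdot(D+\varepsilon V)\cdot V=\varepsilon\,D\cdot V^2
    =-\varepsilon\,D\cdot\Gamma\leq0 .
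  \]
  Hence $D\cdot\Gamma=0$, and therefore
  \[
    0\leq(D+\varepsilon V)\cdot\Gamma=\varepsilon\,(V|_{S_0})^2 .
  \]
  But on the normalization of $S_0$, the divisor $V|_{S_0}$ is nonzero and
  exceptional over $X_0$, so its square is negative. Thus $V=0$.
\end{proof}

\subsection{The simultaneous resolution}

\begin{lemma}
  Near every point $y\in\cY'$ over the origin, there is an isomorphism
  $\cY'\cong(\CC^2/G)\times\Delta$ over $\Delta$. Here $G$ is a finite diagonal
  group, $H$ corresponds to one or both coordinate axes, and $G$ acts freely
  outside the preimage of $H$.
  \label{lem:Product}
\end{lemma}

\begin{proof}
  By corollary \ref{cor:NoSmall} the fiber over the origin lies in $H$, and
  $Y'_0\setminus H\cong X_0\setminus\{0\}$ is smooth. Since $(\cY',H+Y'_0)$ is lc,
  the point $y$ is not an lc center of the dlt pair $(\cY',H)$. So it lies on one or
  two components of $H$.

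  \vspace{0.3cm}
  \noindent
  \textit{Case I:} $y$ lies on two components. Apply lemma \ref{lem:Local} to them.
  We are in case (i). By adjunction to the curve $\{z_1=z_2=0\}$, log canonicity of
  $(\cY',H+Y'_0)$ forces $t$ to have a simple zero on this curve. So $(z_1,z_2,t)$
  are coordinates on the cover. This gives the product structure, and $\nu(y)=0$.

  \vspace{0.3cm}
  \noindent
  \textit{Case II:} $y$ lies on one component. Apply lemma \ref{lem:Local} with
  $D_1=H$, $D_2=Y'_0$ and $z_2=t$. In case (i) we complete $(z_1,t)$ by a
  semi-invariant coordinate. Again we get the product structure and $\nu(y)=0$.

  Case (ii) can occur only at finitely many points, since these are lc centers.
  There the cover is $\{vw=\varphi(z_1,t)\}$. We have $\varphi(0,t)\not\equiv0$
  because $\tilde D_1$ is normal, and $\varphi(z_1,0)\not\equiv0$ because
  $Y'_0\setminus H$ is smooth. For small $t\neq0$ the function $\varphi(\cdot,t)$
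  therefore has $\ell\geq1$ distinct roots near $0$, none of them equal to $0$. The
  fibers of $z_1$ on the cover of $M_y\setminus H$ are annuli, except for nodal
  curves over these $\ell$ roots. So this cover has Euler characteristic $\ell$, and
  $\nu(y)>0$.

  \vspace{0.3cm}
  By (T5) and lemma \ref{lem:BMY}, the sum of these positive values of $\nu$ equals
  $\chi(Y'_t\setminus H)=0$. Hence case (ii) does not occur.
\end{proof}

\begin{proposition}
  A $\mu$-constant deformation whose nearby fiber has a non-quotient singularity is
  equisingular.
  \label{prop:NonQuotient}
\end{proposition}

\begin{proof}
  A cyclic quotient singularity is resolved by repeatedly blowing up its singular
  points \cite{Tju68}, and these blowups are toric. By lemma \ref{lem:Product},
  repeatedly blowing up the singular curves of $\cY'$ therefore gives a model
  $(\cZ,\cE)$ as in the definition of equisingularity. So the claim holds after the
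  base change $t=u^e$. It remains to descend.

  All fibers of $(\cZ,\cE)$ have the same weighted graph. Blowing down families of
  $(-1)$-curves, we may assume that every fiber is the minimal good resolution. By
  negative definiteness there is a divisor $P$ supported on $\cE$ which has positive
  degree on all exceptional curves, and so is relatively ample.

  A deck transformation $u\mapsto\zeta u$ induces a bimeromorphic map
  $\sigma:\cZ\dashrightarrow\cZ$. It restricts to isomorphisms between general
  fibers, because the minimal good resolution is unique. On a dense open subset of
  $Z_0$ it is the identity. So $\sigma$ is an isomorphism in codimension one. The
  divisor $\sigma_*P$ has positive degree on the exceptional curves of a general
  fiber, hence on those of every fiber. Thus $\sigma$ carries a relatively ample
  divisor to a relatively ample divisor, and is an isomorphism.

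  The group $\ZZ/e$ now acts on $\cZ$ and fixes $Z_0$ pointwise. In particular it
  preserves each component of $\cE$. By averaging we find local coordinates
  $(z_1,z_2,u)$ along $Z_0$ in which $z_1,z_2$ are invariant and the components of
  $\cE$ are among the $\{z_i=0\}$. The quotient has coordinates $(z_1,z_2,t)$ and is
  the required model of the original deformation.
\end{proof}

\subsection{Nearby fibers with quotient singularities}

We now assume that $X_t$ has only quotient singularities, or none. Write $\omega$
for the canonical sheaf of $\cX$ and $\omega^{[j]}$ for its reflexive powers. The
sheaf $\omega$ is Cohen-Macaulay and restricts to the canonical sheaf of each
fiber.

\begin{lemma}
  The singularity $X_0$ is rational, and $\omega^{[n]}$ is trivial for some
  $n\geq1$.
  \label{lem:Rational}
\end{lemma}

\begin{proof}
  Every holomorphic $2$-form on $X_0\setminus\{0\}$ equals $\Omega_0$ for some
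  section $\Omega$ of $\omega$. Since $H^2(X_t;\CC)=0$, it is square integrable by
  lemma \ref{lem:L2}. By Laufer's criterion \cite{Lau72}, $X_0$ is rational.

  Let $j$ be a common multiple of the orders of the local groups of $X_t$. A
  reflexive sheaf on a normal threefold is Cohen-Macaulay outside a discrete set. So
  for small $t\neq0$ the restriction of $\omega^{[j]}$ to $X_t$ is reflexive, and
  hence invertible. Thus $\omega^{[j]}$ is invertible on $U$. Since $\Pic(U)$ is
  finite, some power is trivial on $U$, and by reflexivity on $\cX$.
\end{proof}

Take $n$ minimal, so that $n=1$ precisely when $X_0$ is Gorenstein. Consider the
canonical cover
\[
  q:\tilde\cX\to\cX,\qquad
  q_*\cO_{\tilde\cX}=\bigoplus_{j=0}^{n-1}\omega^{[j]},
\]
see \cite[5.19]{KM98}. It is a normal germ, and $q$ is \'etale exactly over the
Gorenstein points. In particular $f\circ q$ is a family in the sense of section 2,
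and its nearby fiber $\tilde X_t$ has only quotient singularities. The covering
group $G\cong\ZZ/n$ acts on the summand $\omega$ by a faithful character $\psi$. The
canonical sheaf of $\tilde\cX$ has a generator $\Omega$ of character $\bar\psi$. We
indicate eigenspaces by subscripts.

\begin{lemma}
  $H^1(\tilde X_t;\CC)_\psi=0$.
  \label{lem:TwistedH1}
\end{lemma}

\begin{proof}
  Let $a$ be a class in this space. By lemma \ref{lem:H1}(ii) it extends uniquely to
  $\tilde U=\tilde\cX\setminus\{0\}$. Since $\omega$ has depth $3$,
  \begin{equation}
    H^1(\tilde U,\cO)_\psi=H^1(U,\omega)=0 .
    \label{eqn:Depth}
  \end{equation}
  Choose a smooth model $\cW$ of $\tilde\cX$ on which $S_0$ is a good resolution of
  the normalization of $\tilde X_0$, with exceptional set $E$. The residues of $a$
  along the vertical divisors give a linear relation between their classes. By (T3)
  the residues vanish, so $a$ extends to $\cW$.

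  Consider the real class $\theta=i\,a\cup\bar a$ on $\cW$. Its restriction to $W_t$
  is pulled back from
  \[
    H^2(\tilde X_t;\RR)^G=H^2(X_t;\RR)=0 .
  \]
  By lemma \ref{lem:Kernel}, $\theta$ is the class of a real combination $Z$ of
  vertical divisors. From $a\cup a=0$ we get $\theta^2=0$, so $Z^2\cdot S=0$ for
  every vertical divisor $S$. Since $Z$ is compact and $W_0$ is principal,
  \[
    0=Z^2\cdot W_0=(Z|_{S_0})^2 .
  \]
  By negative definiteness $Z|_{S_0}=0$. Hence $\int_C a\cup\bar a=0$ for every curve
  $C\subset E$.

  By (\ref{eqn:Depth}) the image of $a$ in $H^1(S_0,\cO)$ vanishes outside the
  compact set $E$. It therefore comes from $H^1_c(S_0,\cO)$. This group is dual to
  $H^1(S_0,K_{S_0})$, which is zero by Grauert-Riemenschneider. So $a$ maps to zero
  in $H^1(S_0,\cO)$. In particular each $a|_C$ is the class of a holomorphic form,
  and $\int_C a\cup\bar a=0$ forces $a|_C=0$.

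  It follows that $a|_E$ comes from the first cohomology of the dual graph of $E$.
  That space injects into $H^1(E,\cO_E)$, so $a|_E=0$. As $S_0$ retracts onto $E$,
  the class $a$ vanishes on the link of $\tilde X_0$. By lemma \ref{lem:H1}(i),
  $a=0$.
\end{proof}

\begin{proposition}
  Suppose that $n=1$, or that $X_t$ has a non-Gorenstein point. Then
  $\cX\cong X_0\times\Delta$ over $\Delta$.
  \label{prop:Quotient}
\end{proposition}

\begin{proof}
  Let $r$ be the number of non-Gorenstein points of $X_t$, and assume first that
  $n>1$. The $\psi$-eigensheaf of $q_*\CC$ on $X_t$ vanishes at these $r$ points and
  is a local system of rank one elsewhere. Its Euler characteristic is $1-r$. It has
  no sections because $\tilde X_t$ is connected, and no first cohomology by lemma
  \ref{lem:TwistedH1}. So
  \[
    \dim H^2(\tilde X_t;\CC)_\psi=1-r .
  \]
  Since $r\geq1$, we get $r=1$, and this space vanishes. So does its conjugate, which
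  contains the class of $\Omega_t$. If $n=1$, then all of $H^2(\tilde X_t;\CC)$ is
  zero. In both cases $\Omega_t$ is exact.

  By lemma \ref{lem:L2}, $\Omega_0$ is square integrable. Its $n$-th power is the
  pullback of a generator of $\omega_{X_0}^{[n]}$, so this says that $X_0$ is klt. By
  inversion of adjunction $(\cX,X_0)$ is plt, and hence so is
  $(\tilde\cX,\tilde X_0)$ \cite[5.50, 5.20]{KM98}. Therefore $\tilde X_0$ is normal,
  klt and Gorenstein. It is smooth or a rational double point.

  We claim that $\tilde\cX$ is a trivial deformation. This is clear if $\tilde X_0$
  is smooth. Otherwise write $\tilde\cX=\{F=0\}\subset\CC^3\times\Delta$, where $G$
  acts diagonally on $(x,y,z)\in\CC^3$ and $F$ is semi-invariant. Put
  $F_0=F|_{t=0}$. Since $G$ acts freely on $\tilde X_0\setminus\{0\}$, no element
  other than $1$ fixes a plane pointwise.

  Suppose a point $p\in\tilde X_t$ has a stabilizer $G_1$ of order $n_1$ with
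  $1<n_1<n$. Then $p$ is a nonzero point of a coordinate axis, say the $z$-axis,
  which $G_1$ fixes pointwise. By freeness $F_0$ is not identically zero on this
  axis, so $F$ is $G_1$-invariant. A generator
  $\operatorname{diag}(\alpha,\beta,1)$ of $G_1$ thus multiplies $\Omega$ by
  $\alpha\beta$. Consequently $\alpha$, $\beta$ and $\alpha\beta$ are all primitive
  $n_1$-th roots of unity, and so $n_1$ is odd. The only $G_1$-invariant quadratic
  monomial is then $z^2$, and it must occur in $F_0$. Hence $\tilde X_t$ meets the
  $z$-axis in at most two points, and $n=2n_1$. The involution in $G$ preserves
  $z^2$, and therefore $F$. It sends $\Omega$ to $-\Omega$, so it has determinant
  $-1$. Since it fixes no plane, it is $-\mathrm{id}$. Then $F_0$ is a multiple of
  $z^2$ plus terms of order at least $4$, which is impossible for a rational double
  point.

  So for $n>1$ the cover $\tilde X_t\to X_t$ is totally ramified over one point and
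  unramified elsewhere. For every $n$ we obtain $\chi(\tilde X_t)=1$, and by
  (\ref{eqn:Mu}) the total Milnor number of $\tilde X_t$ equals $\mu(\tilde X_0)$. In
  the semiuniversal deformation of a rational double point, the singularities of a
  noncentral fiber correspond to a proper subdiagram of the Dynkin diagram
  \cite{Slo80}, and have smaller total Milnor number. So the classifying map of
  $\tilde\cX$ is constant, which proves the claim.

  Writing $\tilde X_0$ as a quotient of $\CC^2$, we get a finite map of germs
  $\CC^2\times\Delta\to\cX$ over $\Delta$ which is \'etale in codimension one. The
  preimage of $\cX\setminus\Sigma$ is simply connected, so the map is Galois. The
  Galois group fixes $t$. Linearizing its action gives
  $\cX\cong X_0\times\Delta$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of theorem \ref{thm:Main}]
  If $X_t$ has a non-quotient singularity, (a) holds by proposition
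  \ref{prop:NonQuotient}. Otherwise (a) holds by proposition \ref{prop:Quotient},
  unless $X_0$ is not Gorenstein and all points of $X_t$ are. In that case the
  singularities of $X_t$ are rational double points, and $X_0$ is rational by lemma
  \ref{lem:Rational}. The sheaf $\omega|_U$ is a nontrivial line bundle. By lemma
  \ref{lem:H1}(iii) its class in the finite group $H^2(X_t)$ is nonzero, so (b)
  holds. The two cases exclude each other, because $X_t$ is contractible in case (a).
\end{proof}

\begin{proof}[Proof of corollary \ref{cor:Classes}]
  We have to exclude (b), and only the determinantal case needs an argument. Let
  $\cX$ be defined by the $s$-minors of an $m\times n$ matrix $A(x,t)$ with
  $m\leq n$, and suppose that (b) holds. After splitting off an invertible block we
  may assume $A(0,0)=0$. Then $s\geq2$, because $X_0$ is not a complete
  intersection. So $X_0$ has embedding dimension $N$.

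  Put $c=N-2$. Being rational, $X_0$ has multiplicity $c+1$ \cite{Art66}. Modulo two
  general linear forms, the minors therefore generate the square of the maximal ideal
  in $c$ variables. This forces $s=2$, $c=(m-1)(n-1)$ and
  $\binom m2\binom n2\geq\binom{c+1}2$. The inequality is equivalent to
  $(m-2)(n-2)\leq0$. So $m=2$ and $N=n+1$, and $n\geq3$ since $X_0$ is not a
  hypersurface.

  At a zero of $A$ the surface $X_t$ would have embedding dimension $N\geq4$, which
  (b) forbids. Hence $A$ has rank one on $U$. As in \cite{FKZ15} and \cite{Zach16},
  consider the Tjurina transform of the total space,
  \[
    \mathcal T=\{(x,t,\lambda):\lambda A(x,t)=0\}\subset B\times\Delta\times\PP^1 .
  \]
  It is the union of a copy of $U$ and the curve $\{0\}\times\PP^1$. It is defined by
  $n$ equations in dimension $n+3$, so this curve lies in the closure of $U$. Since
  $\Pic(U)$ is finite, $\cO_{\PP^1}(k)$ is trivial on $U$ for some $k>0$. It is then
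  trivial on the normalization of $\mathcal T$, in which $U$ has a complement of
  codimension two. But it has positive degree on the curves over
  $\{0\}\times\PP^1$. This contradiction excludes (b).

  It remains to compare the embedded types. Let $(\cZ,\cE)$ be the simultaneous
  resolution, and let $\rho$ be the squared norm of a section defining $\cE$, for some
  Hermitian metric. For $\delta>0$ small and independent of $t$, the function $\rho$
  has no critical points on $Z_t\cap\{0<\rho\leq\delta\}$. So the manifolds
  $Z_t\cap\{\rho\geq\delta\}$ are all diffeomorphic. On a fixed fiber, after further
  blowups, both $\rho$ and the squared distance from the singular point are locally a
  positive function times a monomial in the $|z_i|^2$, where the $z_i$ define the
  exceptional curves. A vector field patched from local Euler fields increases both
  functions near these curves. Hence $Z_t\cap\{\rho\geq\delta\}$ is diffeomorphic to
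  the complement of a small Milnor ball in $X_t$. For $t=0$ this complement is
  $L\times[0,1]$, so the same holds for all $t$. The two links are thus concordant in
  $S^{2N-1}$, where they have codimension $2N-4\geq4$. By Hudson's theorem
  \cite{Hud70} they are ambient isotopic.
\end{proof}

\vspace{0.5cm}
The theorem is particular to surfaces, where the single number $\chi(X_t)$ controls
all the Betti numbers of the nearby fiber. In dimension three, classes of different
degrees can cancel. For instance, the $2$-minors of
\[
  \begin{pmatrix} x & y & z\\ v & w & x^2+y^2\end{pmatrix}
\]
define an isolated singularity in $\CC^5$ whose Tjurina transform has a single node.
By \cite[Theorem 4.4]{FKZ15} its Milnor fiber has $b_1=0$ and $b_2=b_3=1$. Its
smoothing therefore has Euler characteristic $1$ and is not topologically trivial.

\end{document}
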